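\documentclass[11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Confdim}{Confdim}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\V}{\mathcal V}
\newcommand{\nn}{\mathbf n}
\newcommand{\eps}{\varepsilon}

\title{Crossings and conformal dimension for Gromov--Thurston manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the boundary at infinity of cyclic covers of a closed hyperbolic $n$-manifold $M$, $n\ge4$, branched along a totally geodesic submanifold $V$ of codimension two. For sequences such as those given by congruence subgroups, we compute its conformal dimension to first order: it exceeds $n-1$ by a constant times $\vol(V)/\vol(M)$. The same formula holds for the critical exponent of $L^p$-cohomology. The constant depends only on $n$ and the degree of the cover, and is eventually strictly increasing in the degree. In particular, covers of two given large degrees are not quasi-isometric once the congruence level is deep enough.
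\end{abstract}

\section{Introduction}

Conformal dimension, introduced by Pansu \cite{pansu89}, is one of the few numerical quasi-isometry invariants of a hyperbolic group. It is also hard to compute. The standard cases where its value is known are rank one symmetric spaces \cite{pansu89} and Fuchsian buildings \cite{bourdon}, and both have large isometry groups. In this paper we consider the negatively curved manifolds of Gromov and Thurston \cite{gt}, where no such symmetry is available.

Let $M$ be a closed oriented hyperbolic manifold of dimension $n\ge4$, and let $V\subset M$ be a nonempty, closed, embedded, totally geodesic submanifold of codimension two. For $k\ge2$, let $X_k(M,V)$ be the simply connected cover of $\HH^n$ branched to order $k$ along every lift of $V$. When $V$ bounds an oriented hypersurface, this is the universal cover of a $k$-fold cyclic branched cover of $M$, called a Gromov--Thurston manifold. See \cite{hamenstadt} for a survey.

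Sisto and Viaggi \cite{sv} use Dehn fillings to tell these manifolds apart up to homotopy. It is natural to ask what remains visible up to quasi-isometry, and in particular what the conformal dimension is and whether it depends on $k$. Topology gives the lower bound $n-1$ and entropy gives an upper bound. Cavallucci and Incerti-Medici \cite{cim} have determined the entropy of the cone metric, which grows like a multiple of $\log k$. Infinite families of pairwise non-quasi-isometric manifold groups have recently been obtained in \cite{ma,virtual}, in the second case through lower bounds on conformal dimension that come from buildings. None of this determines the conformal dimension of a branched cover.

Our main result computes it to first order when the branch locus is thinly spread. Let $R=R(M,V)$ be half the least distance between two lifts of $V$ to $\HH^n$.

\begin{definition}
A sequence $(M_i,V_i)$ is \emph{sparse} if the injectivity radius and the first nonzero Laplace eigenvalue of $M_i$ are bounded away from $0$, $R_i\to\infty$, and $\log\vol(M_i)=o(e^{(n-1)R_i})$.
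\end{definition}

The usual congruence examples are sparse (Lemma \ref{lem:examples}). We write $\Confdim$ for the Ahlfors regular conformal dimension, and $p(X)$ for the infimum of those $p$ with $L^pH^1(X)\ne0$.

\begin{theorem}\label{thm:main}
For $n\ge4$ and $k\ge2$ there is a constant $c(n,k)>0$ with the following property. If $(M_i,V_i)$ is sparse and $X_i=X_k(M_i,V_i)$, then both $\Confdim(\partial X_i)$ and $p(X_i)$ are of the form
\[
n-1+\big(c(n,k)+o(1)\big)\,\frac{\vol(V_i)}{\vol(M_i)} .
\]
\end{theorem}

So the relative volume of the branch locus is, asymptotically, a quasi-isometry invariant. The constant is given by a variational problem on a single branched cover of the round sphere, see \eqref{eq:constant}.

The idea comes from the work of Parlier and Wu \cite{pw} on surface amalgams. They observe that, by equidistribution, long geodesics cross a pasting curve at a rate proportional to its length divided by the area, and that each crossing multiplies the number of lifts. This bounds the entropy from below by a linear function of the pasting length. Related estimates are due to Buyalo \cite{buyalo} and to Ledrappier and Lim \cite{ll}. We use the same count, with the energy of a differential form on a large sphere in place of the number of lifts. This energy is essentially conserved as long as the radii avoid the branch locus, and each passage near the locus changes it by an amount we can identify.

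There is one real difference. A crossing can only increase the number of lifts, but the change in energy depends on the direction of the form, and a priori it can have either sign. We therefore also equidistribute the directions. The average over directions turns out to be strictly positive, by Liouville's theorem on conformal maps. This is where $n\ge4$ is needed.

We then study how the constant depends on the degree.

\begin{theorem}\label{thm:degree}
For each $n\ge4$, the sequence $c(n,k)$ is bounded, and there is $k_0(n)$ such that $c(n,k)<c(n,k+1)$ for all $k\ge k_0(n)$.
\end{theorem}

\begin{corollary}\label{cor:degree}
Let $(M_i,V_i)$ be sparse and let $K> k_0(n)$. For all large $i$, the conformal dimension of $\partial X_k(M_i,V_i)$ is strictly increasing in $k$ for $k_0(n)\le k\le K$. In particular, the Gromov--Thurston manifolds of these degrees have pairwise non-quasi-isometric fundamental groups.
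\end{corollary}

The corollary follows at once from the two theorems. It is not a full quasi-isometry classification: how large $i$ must be depends on $K$, and we do not compare degrees below $k_0(n)$. We also have no closed formula for $c(n,k)$.

Several tools are borrowed. Adding up the effects of isolated inclusions is the dilute approximation from the theory of composites, where duality and null Lagrangians are also standard \cite{milton}. Transporting forms along geodesics to study $L^p$-cohomology is Pansu's method \cite{pansu08}. Correcting a flow around sparse obstacles, scale by scale, was done for carpets by Mackay, Tyson and Wildrick \cite{mtw}.

\medskip
\noindent\textbf{Outline of the paper.} Section \ref{sec:prelim} describes the geometry of large spheres in $X_k(M,V)$ and analyzes a single branching subspace. In Section \ref{sec:count} we count crossings, deduce the upper and lower bounds in Theorem \ref{thm:main}, and prove Theorem \ref{thm:degree}.

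\section{Preliminaries and technical lemmas}\label{sec:prelim}

Throughout, $m=n-1\ge3$ and $\eta=\vol(V)/\vol(M)$. The set of lifts of $V$ to $\HH^n$ is denoted by $\V$, and $\pi\colon X=X_k(M,V)\to\HH^n$ is the branched covering. Positive constants $C$ and $c$ may change from line to line, and depend only on $n$ and $k$ unless we say otherwise. We always take $R$ large. The $R$-neighborhood of $V$ is embedded, so comparing its volume with $\vol(M)$ gives
\begin{equation}\label{eq:eta}
\eta\le Ce^{-mR}.
\end{equation}

\subsection{Gromov--Thurston manifolds}

We begin with examples, of the kind used in \cite{gt,fp}. Let $\Gamma(1)$ be the cocompact group of isometries of $\HH^n$ given by the matrices over $\Z[\sqrt2]$ that preserve $x_1^2+\dots+x_n^2-\sqrt2x_0^2$. For a large prime $N$, let $\Gamma(N)$ be the principal congruence subgroup of level $N$ and let $M_N=\Gamma(N)\backslash\HH^n$. The reflections $\tau_1,\tau_2$ in the coordinates $x_1,x_2$ act on $M_N$. Let $V_N$ be their common fixed set.

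\begin{lemma}\label{lem:examples}
The sequence $(M_N,V_N)$ is sparse, and $X_k(M_N,V_N)$ is the universal cover of a Gromov--Thurston manifold of degree $k$.
\end{lemma}

\begin{proof}
The spectral gap is due to Burger and Sarnak \cite{bs}, and $\vol(M_N)\le N^C$. If $\gamma\in\Gamma(N)$ is nontrivial, then $\gamma-I$ has an entry $Nx$ with $0\ne x\in\Z[\sqrt2]$. The Galois conjugate of this entry is bounded, so $|x|\ge N/C$. Since $\Gamma(N)$ is normal in $\Gamma(1)$, it follows that $\gamma$ moves every point by at least $2\log N-C$.

An element of $\Gamma(N)\tau_j$ with a fixed point is an involution, and its trace modulo $N$ shows that it is a reflection. If two reflections, one for each $j$, fix a common point, then their commutator lies in $\Gamma(N)$ and is trivial. So each element of $\V$ is the axis of a half-turn in $\Gamma(N)\tau_1\tau_2$. The product of two different half-turns is a nontrivial element of $\Gamma(N)$, which gives $4R\ge2\log N-C$. This proves sparseness.

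The fixed sets of $\tau_1$ and $\tau_2$ are embedded orthogonal hypersurfaces. In a cover of degree at most $4$, their preimages bound regions $U_1$ and $U_2$. The preimage of $V_N$ then bounds the oriented hypersurface $\partial U_1\cap U_2$. Passing to this cover does not change $X$.
\end{proof}

\noindent\textbf{The smooth metric.} As in \cite{gt}, we replace the cone metric near each component of the branch locus by
\[
dr^2+\varsigma(r)^2d\theta^2+\cosh^2(r)\,g_{\HH^{n-2}},\qquad \theta\in\R/2\pi k\Z .
\]
Here $\varsigma=\sinh(r)/k$ for $r\le r_1$, $\varsigma=\sinh(r)$ for $r\ge r_0$, and $\varsigma',\varsigma''>0$ for $r>0$. The function $\varsigma$ depends only on $k$. The new metric is smooth, negatively curved and bi-Lipschitz to the cone metric. It has curvature $-1$ outside the \emph{shells} $\{r_1\le r\le r_0\}$.

Along a geodesic, $r$ is convex, and $r''\ge c(1-r'^2)$ inside a shell. Hence a geodesic visits a given shell in at most two intervals, each of bounded length.

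We say that a geodesic segment \emph{crosses} a component of the branch locus if it comes within distance $r_0+3$ of it. Segments of length at most $R$ cross at most one component.

\subsection{Large spheres}

Fix $o\in X$. Let $S$ be the unit sphere in $T_oX$, identified with $\partial X$, and let $\gamma_z$ be the ray in direction $z$. For $t\ge1$, the sphere of radius $t$ induces on $S$ a metric $g_t$, a measure $\mu_t$ and a shape operator $A_t$. We write $B_t(z,r)$ for balls in $g_t$, and $B_t(z)=B_t(z,1)$. Let $\nu(z;t,t')$ be the number of components crossed by $\gamma_z([t,t'])$.

We use the following standard consequences of the Riccati equation and its derivatives. We have $c\le A_t\le C$, and all covariant derivatives of $A_t$ are bounded. The metrics $g_t$ have uniformly bounded geometry, and $g_{t'}\ge e^{2c(t'-t)}g_t$ for $t'\ge t$. The Jacobian $d\mu_{t'}/d\mu_t$ varies by a bounded factor on each ball $B_{t'}(z,5)$.

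Let $\omega$ be a smooth $\ell$-form on $S$, let $q\in[1,m+1]$ and put $\lambda=m-\ell q$. We define a function and two measures on $S$ by
\[
h_t(z)=\sup_{B_t(z)}\big(|\omega|_t+|\nabla\omega|_t\big),\qquad
E_t=e^{-\lambda t}|\omega|_t^q\,\mu_t,\qquad H_t=e^{-\lambda t}h_t^q\,\mu_t,
\]
where norms and derivatives refer to $g_t$. A superscript indicates the form when necessary. Inequalities between measures at a point refer to their densities.

\begin{lemma}\label{lem:distortion}
There is $K=K(n,k)$ such that the following hold for $1\le t\le t'$ and $\nu=\nu(z;t,t')$.
\begin{enumerate}
\item[(a)] On $B_{t'}(z,2)$, the metrics $e^{-2(t'-t)}g_{t'}$ and $g_t$ are $K^{1+\nu}$-bi-Lipschitz, and
\[
|\omega|_{t'}+|\nabla\omega|_{t'}\le K^{1+\nu}e^{-\ell(t'-t)}\big(|\omega|_t+|\nabla\omega|_t\big).
\]
Moreover, $E_{t'}\le H_{t'}\le K^{1+\nu}H_t$ at $z$.
\item[(b)] Suppose that $0\le s\le R/10$, $t'\ge t+s$ and $\nu(z;t+s/2,t')=0$. Then
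\[
|\nabla\omega|_{t'}\le Ce^{-s/2}e^{-\ell(t'-t)}\big(|\omega|_t+|\nabla\omega|_t\big)\quad\text{on }B_{t'}(z,2),
\]
and $|H_{t'}-E_{t+s}|\le Ce^{-s/2}H_t$ at $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a ray avoids the shells during $[t,t+u]$, then along it
\begin{equation}\label{eq:free}
e^{-2u}g_{t+u}=g_t(J_u\cdot,J_u\cdot),\qquad J_u=\tfrac12(1+A_t)+\tfrac12e^{-2u}(1-A_t).
\end{equation}
These metrics are uniformly bi-Lipschitz to $g_t$ and have bounded derivatives. So $|\omega|_{t+u}\le Ce^{-\ell u}|\omega|_t$ and $|\nabla\omega|_{t+u}\le Ce^{-(\ell+1)u}(|\omega|_t+|\nabla\omega|_t)$. A time interval of bounded length costs a bounded factor. A ray from $B_{t'}(z,2)$ visits at most $\nu$ shells during $[t,t']$, so this interval splits into at most $4\nu+1$ intervals of these two kinds. This proves (a).

For (b), use (a) on $[t,t+s/2]$, where there is at most one crossing, and \eqref{eq:free} afterwards. The latter gives the gradient bound, and also $e^{-2t'}g_{t'}=(1+O(e^{-s}))e^{-2(t+s)}g_{t+s}$. Since $0\le h_{t'}(z)-|\omega|_{t'}(z)\le2\sup_{B_{t'}(z)}|\nabla\omega|_{t'}$, the last assertion follows.
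\end{proof}

Fix a small constant $c_0>0$. We call $z$ \emph{$s$-clear at time $\tau$} if $\gamma_z([\tau-s/2,\tau])$ stays at distance at least $c_0s$ from the branch locus.

\begin{lemma}\label{lem:clear}
Let $s\le R/10$ be large. The points of $B_t(z)$ within $g_{t+s}$-distance $3$ of a point that is not $s$-clear at time $t+s$ form a set of $\mu_t$-measure at most $Ce^{-s/2}$.
\end{lemma}

\begin{proof}
Only one component $W\cong\HH^{m-1}$ of the branch locus is close enough to $\gamma_z(t)$ to matter. Let $D=c_0s+5$ and $u\le s$. The part of $W$ within distance $u+D+1$ of $\gamma_z(t)$ is covered by $Ce^{(m-2)(u+D)}$ unit balls. So the rays from $B_t(z)$ that are $D$-close to $W$ at time $t+u$ have $\mu_{t+u}$-measure at most $Ce^{(m-2)u+CD}$. By Lemma \ref{lem:distortion}(a), their $\mu_t$-measure is at most $Ce^{CD-2u}$. Sum over integers $u\ge s/2-1$ and take $c_0$ small.
\end{proof}

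\noindent\textbf{Flat charts.} In upper half-space coordinates $(w,y)\in\R^m\times\R_{>0}$, a non-vertical $W\in\V$ is a hemisphere in a vertical hyperplane. We denote its center by $x_W\in\R^m$, its radius by $\rho_W$, and the normal line of the hyperplane by $\nn_W$. Its \emph{top} is the point $(x_W,\rho_W)$. Different tops are at distance at least $2R$.

Let $z$ be $s$-clear at time $\tau$, with $s$ large. Choose coordinates in which $\pi\gamma_z$ passes vertically down through $(0,1)$ at time $\tau$. For $z'\in B_\tau(z,5)$, let $F(z')\in\R^m$ be the endpoint of the hyperbolic geodesic tangent to $\pi\gamma_{z'}$ at time $\tau$. The ray $\pi\gamma_{z'}$ follows this geodesic at least until its next crossing. By \eqref{eq:free}, $A_\tau$ tends to the identity with all derivatives as $s\to\infty$. So our piece of sphere converges smoothly to the horosphere $y=1$, and $F$ becomes smoothly close to an isometry.

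Let $\mathcal W$ be the set of $W\in\V$ with $|x_W|\le3$ and $\rho_W\le1$. Clearness gives $\rho_W\le Ce^{-c_0s}$ for $W\in\mathcal W$. There is a constant $L_0$ with the following property:
\begin{equation}\label{eq:first}
\begin{gathered}
\text{if $z'\in B_\tau(z,2)$ first crosses a lift of $W$ at time $\tau+u$, $u\ge0$, then}\\
W\in\mathcal W,\qquad |F(z')-x_W|\le L_0\rho_W,\qquad e^{-u}\le L_0\rho_W .
\end{gathered}
\end{equation}
Here ``first'' means first after time $\tau$. Indeed, if $W$ reached height $1$, then following it upwards we would come within bounded distance of $(0,1)$, contradicting clearness. The two inequalities are then immediate from the shape of $W$.

For $W\in\mathcal W$ and fixed $L\ge L_0$, put
\[
t_W=\tau+\log(1/\rho_W),\qquad D_W(L)=F^{-1}\big(B(x_W,L\rho_W)\big).
\]
Suppose one ray from $D_W(L)$ has no crossing during $[\tau,t_W-\log(10L)]$. Then all of them avoid the shells during this interval, and at its end $D_W(L)$ lies in the unit ball centered at that ray. This ball has $\mu_\tau$-measure at most $C(L\rho_W)^m$.

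\subsection{A single branching subspace}

Let $W_0$ be the hemisphere with center $0$, radius $1$ and normal the last coordinate axis. Let $X_0$ be the $k$-fold cover of $\HH^n$ branched along $W_0$ alone, with its smooth metric. Lift the horoball $\{y>L_0\}$ to one sheet. Its downward vertical lines, at height $e^{-u}$ at time $u$, extend to geodesics of $X_0$. They are indexed by $w\in\R^m$, and their endpoints identify $\R^m\cup\{\infty\}$ with $\partial X_0$.

The horospheres induce metrics $\hat g_u$ on $\R^m$. As in Lemma \ref{lem:distortion}, the metrics $e^{-2u}\hat g_u$ are uniformly bi-Lipschitz to the Euclidean one, and they converge pointwise to a measurable metric $\hat g$. It is Euclidean outside $B(0,L_0)$, and it is invariant under the group $O(m-1)\times\{\pm1\}$ that preserves $W_0$.

Let $\Omega\subset\R^m$ be the set of geodesics that do not end on the boundary of the branch locus. Projecting endpoints gives a connected $k$-fold covering
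\[
\mathcal D\colon\Omega\cup\{\infty\}\to S^m\setminus\partial W_0 .
\]
It is the identity outside $B(0,L_0)$. On $\Omega$, the metric $\hat g$ is smooth and $\mathcal D$ is conformal for it, by \eqref{eq:free}.

For $\ell\in\{1,m-1\}$ and a constant $\ell$-form $\alpha$ of Euclidean norm $1$, define
\begin{equation}\label{eq:P}
P_\ell(\alpha)=\inf_\sigma\int_{\R^m}\Big(|\alpha+d\sigma|_{\hat g}^{m/\ell}\sqrt{\det\hat g}-1\Big)\,dw,
\end{equation}
where $\sigma$ ranges over smooth compactly supported $(\ell-1)$-forms. This is the change in energy caused by one crossing. Let $\bar P_\ell$ be its average over $\alpha$, and let $b$ be the volume of the unit ball in $\R^{m-1}$. The constant in Theorem \ref{thm:main} is
\begin{equation}\label{eq:constant}
c(n,k)=\bar P_1/b .
\end{equation}

\begin{lemma}\label{lem:dual}
For every unit $1$-form $e$, we have $P_{m-1}(*e)=-P_1(e)/(m-1)$. In particular, both functions are bounded.
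\end{lemma}

\begin{proof}
Let $m'=m/(m-1)$, and pair $1$-forms with $(m-1)$-forms by $\beta\wedge v=\langle\beta,v\rangle\,dw$. At each point, the functions
\[
\Phi(\beta)=\tfrac1m|\beta|_{\hat g}^m\sqrt{\det\hat g},\qquad \Psi(v)=\tfrac1{m'}|v|_{\hat g}^{m'}\sqrt{\det\hat g}
\]
are Legendre dual. Put
\[
I(\beta)=\int\Big(\Phi(e+\beta)-\tfrac1m-\langle\beta,*e\rangle\Big),\qquad
J(v)=\int\Big(\Psi(*e+v)-\tfrac1{m'}-\langle e,v\rangle\Big).
\]
Outside $B(0,L_0)$ the integrands are nonnegative, and at most $C(|\beta|^2+|\beta|^m)$ and $C\min(|v|^2,|v|^{m'})$ respectively. So $J$ is convex and continuous on $L^2+L^{m'}$, and $I$ is continuous on the dual space $L^2\cap L^m$. The integrands are Legendre dual, and the pointwise maximizer $v=\Phi'(e+\beta)-*e$ lies in $L^2+L^{m'}$. Hence $I$ is the conjugate of $J$.

Let $Z$ be the space of differentials of smooth compactly supported $(m-2)$-forms. Fenchel--Rockafellar duality \cite{et} gives
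\[
\inf_ZJ=-\min_{Z^\perp}I .
\]
The space $Z^\perp$ consists of the forms $d\varphi$ in $L^2\cap L^m$. Differentials of test functions are dense in it: subtract the mean of $\varphi$ on a large annulus, cut off there using the Poincar\'e inequality for both exponents, and mollify. The linear terms in $I$ and $J$ integrate to zero on compactly supported exact forms. So the left side is $P_{m-1}(*e)/m'$ and the right side is $-P_1(e)/m$. Finally, $\sigma=0$ bounds both functions from above, and so the identity bounds them from below.
\end{proof}

The proof shows that $P_1(e)/m$ is the minimum of $I$ over all $d\varphi\in L^2\cap L^m$. The minimizer is unique by strict convexity.

\begin{lemma}\label{lem:positive}
We have $\bar P_1>0$.
\end{lemma}

\begin{proof}
It suffices to show that $\sum_jP_1(e_j)>0$ for every positively oriented orthonormal basis $e_1,\dots,e_m$. Take test functions $\varphi_j$, and let $U$ be the map with components $u_j=e_j\cdot w+\varphi_j$. Since $\int(\det DU-1)=0$,
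\[
\sum_j\int\Big(\Phi(du_j)-\tfrac1m\Big)=\int\Big(\sum_j\Phi(du_j)-\det DU\Big).
\]
The integrand on the right is nonnegative, by Hadamard's inequality and the inequality of means. Let the $\varphi_j$ converge to the minimizers. Fatou's lemma gives $\sum_jP_1(e_j)\ge0$. If equality holds, the limit $U\in W^{1,m}_{\rm loc}$ is weakly conformal for $\hat g$ and has nonnegative Jacobian.

In that case we apply Liouville's theorem, in the form due to Gehring and Reshetnyak \cite{im}. As $m\ge3$ and $\Omega$ is connected, $U$ is constant on $\Omega$ or equals $\mathcal D$ followed by a single M\"obius transformation. Near infinity $du_j-e_j\in L^2$, so $U$ is not constant and the M\"obius transformation is a Euclidean isometry. Then $U$ has a pole at each of the $k-1$ points of $\Omega$ that $\mathcal D$ sends to $\infty$. This contradicts $U\in W^{1,m}_{\rm loc}$.
\end{proof}

\subsection{Conformal dimension and $L^p$-cohomology}

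The Ahlfors regular conformal dimension of $\partial X$ is the infimum of the dimensions of Ahlfors regular metrics quasisymmetric to a visual metric. The space $L^pH^1(X)$ vanishes if every smooth $u$ with $du\in L^p$ differs from a constant by an $L^p$ function. The exponents for which it does not vanish form a half-line.

Cover $\partial X$, with bounded overlap, by sets comparable to visual balls of radius $r$. Assign nonnegative weights to these sets so that every curve in a given family meets sets of total weight at least $1$. The least possible sum of $p$-th powers of the weights is the \emph{combinatorial $p$-modulus} of the family at scale $r$. It changes by a bounded factor if we change the cover, or change $r$ by a bounded factor \cite{bk}. The orbifold fundamental group acts geometrically on $X$, and $\partial X$ is a sphere, so the following results apply.

\begin{theorem}\label{thm:cited}
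\begin{enumerate}
\item[(a)] {\rm(Bourdon--Pajot \cite{bp})} We have $p(X)\le\Confdim(\partial X)$.
\item[(b)] {\rm(Keith--Kleiner; Carrasco Piaggio \cite{carrasco})} Suppose that for every $\delta>0$, the combinatorial $p$-modulus of the curves of diameter at least $\delta$ tends to $0$ with the scale. Then $\Confdim(\partial X)\le p$.
\end{enumerate}
\end{theorem}

\section{Counting crossings}\label{sec:count}

\noindent\textbf{Notation.} Until Section \ref{sec:degree} we fix $k$ and a sparse sequence, and we usually omit the index $i$. A term $o(1)$ tends to $0$ as $i\to\infty$, uniformly in all times, points and forms. It may depend on parameters that were fixed earlier.

\subsection{The rate of crossings}

The next lemma plays the role that the expected intersection number with the pasting curve plays in \cite{pw}. It also records the directions of the crossings. We write $d\nn$ for the invariant probability measure on lines in $\R^m$.

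\begin{lemma}\label{lem:rate}
For each $i$, choose arbitrary upper half-space coordinates. Suppose that $u_i\to\infty$, $T_i\ge u_i$ and $\eta_i(T_i-u_i)\to\kappa\in[0,\infty)$. Then, against compactly supported continuous functions,
\[
\sum_{W\in\V_i:\ e^{-T_i}\le\rho_W\le e^{-u_i}}\rho_W^m\,\delta_{(x_W,\nn_W)}\ \longrightarrow\ \frac\kappa b\,dx\,d\nn .
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on the sequence and on the test functions. Since the tops are $2R$-separated, the subspaces with $e^{-u-1}\le\rho_W\le e^{-u}$ have centers at least $e^{R-u}/C$ apart. Over a fixed compact set they contribute at most
\begin{equation}\label{eq:window}
C(e^{-mu}+e^{-mR}).
\end{equation}
By sparseness and \eqref{eq:eta}, the scales $u\le A\log\vol(M)$ are negligible on both sides, for any fixed $A$. So we may assume $u_i\ge A\log\vol(M)$.

Write $M=\Gamma\backslash\HH^n$ and $G=SO_0(n,1)$. Let $f=f_1(x)f_2(\rho)f_3(\nn)$ be a smooth compactly supported function on the space of hemispheres, with $f_1,f_2\ge0$ nonzero. Put $\hat f(\Gamma g)=\sum_{W\in\V}f(g^{-1}W)$. At most one term is nonzero, so the derivatives of $\hat f$ are bounded independently of $i$.

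The mean of $\hat f$ defines a $G$-invariant measure on subspaces. It is therefore a multiple of $\rho^{-m-1}dx\,d\rho\,d\nn$. For this last measure, the average $(m-1)$-volume of subspaces per unit volume of $\HH^n$ is the Euclidean integral of the height $y$ over $W_0$, which equals $b$. For $\V$ the same density is $\eta$. Hence $\hat f$ has mean $(\eta/b)\int f\,\rho^{-m-1}dx\,d\rho\,d\nn$.

The bound on the first eigenvalue, together with the classification of unitary representations of $G$ \cite{hirai}, gives uniform exponential decay of matrix coefficients on the orthogonal complement of the constants in $L^2(\Gamma\backslash G)$ \cite{shalom}. Let $n_xa_u$ be the map $(w,y)\mapsto(x+e^{-u}w,e^{-u}y)$, and let $g\in G$ describe our coordinates. Margulis' thickening argument \cite{km}, with the bound on the injectivity radius, gives for $\psi\in C_c^\infty(\R^m)$
\[
\int\psi(x)\hat f(\Gamma gn_xa_u)\,dx=\operatorname{mean}(\hat f)\int\psi+O\big(\vol(M)^{1/2}e^{-cu}\big).
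\]
Integrate over $u\in[u_i,T_i]$. The error is $o(1)$ if $A$ is large. On the left, a subspace $W$ contributes
\[
\rho_W^m\big(\psi(x_W)+O(\rho_W)\big)f_3(\nn_W)\int f_1\int f_2(\rho)\rho^{-m-1}d\rho,
\]
unless $\log(1/\rho_W)$ is outside $[u_i,T_i]$ or within bounded distance of its ends. The end terms and the terms $O(\rho_W)$ are negligible by \eqref{eq:window}. Dividing by the last two integrals proves the lemma.
\end{proof}

From now on, $\kappa>0$ is small and fixed, and $T=\kappa/\eta$. During time $T$, only a proportion $O(\kappa)$ of the rays make a new crossing. We need to know that rays with many crossings do not carry much energy. The argument is the one behind Khasminskii's lemma for Markov processes.

\begin{lemma}\label{lem:free}
Let $\kappa$ be small in terms of $n$ and $k$, and let $s=s_i\to\infty$ with $s\le R/10$. For large $i$, the following holds for all $t\ge1$, $z$ and $\omega$, with $N=e^{-\lambda t}\sup_{B_t(z)}h_t^q$:
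\begin{align*}
H_{t'}(B_t(z))&\le CN&&\text{for }t\le t'\le t+2T,\\
|H_{t'}-E_{t+s}|(B_t(z))&\le C\kappa N&&\text{for }t+s\le t'\le t+2T.
\end{align*}
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the supremum over $t$ and $z$ of $\int_{B_t(z)}K^{\nu(z';t,t+2T)}d\mu_t(z')$. It is finite for each $i$. Put $\tau=t+s$. Let $Z\subset B_t(z)$ consist of the points that are not $s$-clear at time $\tau$, or that have a crossing during $[\tau,t+2T]$.

We claim that there are balls $B_j=B_{t_j}(z_j)$ with $t_j\ge t$ and $\sum_j\mu_t(B_j)\le C\kappa$, such that each $z'\in Z$ lies in some $B_j$ with $\nu(z';t,t_j)\le1$. The non-clear points are covered by unit balls at time $\tau$ of total $\mu_t$-measure $o(1)$, by Lemma \ref{lem:clear}. The clear points are covered by $Ce^{ms}$ unit balls at time $\tau$ with clear centers. In the chart of such a center, \eqref{eq:first} puts a ray whose first crossing is over $W$ in $D_W(L_0)$. This set lies in a unit ball at time $t_W-\log(10L_0)$, of $\mu_\tau$-measure at most $C\rho_W^m$. Only $\rho_W\ge e^{-2T}/L_0$ occurs, so $\sum\rho_W^m\le C\kappa$ by Lemma \ref{lem:rate}. On these balls $\mu_t$ is comparable to $e^{-ms}\mu_\tau$, and the claim follows.

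The Jacobian between $\mu_t$ and $\mu_{t_j}$ is constant up to a bounded factor on $B_j$. Therefore
\begin{equation}\label{eq:bad}
\int_ZK^{\nu(z';t,t+2T)}d\mu_t\le K\sum_j\int_{B_j}K^{\nu(z';t_j,t_j+2T)}d\mu_t\le C\kappa\mathcal A .
\end{equation}
Outside $Z$ there is at most one crossing. So $\mathcal A\le C+C\kappa\mathcal A$, and $\mathcal A\le2C$ for small $\kappa$. The first inequality now follows from Lemma \ref{lem:distortion}(a). For the second, use \eqref{eq:bad} and Lemma \ref{lem:distortion}(a) on $Z$, and Lemma \ref{lem:distortion}(b) outside $Z$.
\end{proof}

\subsection{Adding up the crossings}

The following proposition gives both bounds in Theorem \ref{thm:main}. We set $s=R/10$, so that $s=o(T)$.

\begin{proposition}\label{prop:step}
Let $\ell\in\{1,m-1\}$, let $q=q_i\to m/\ell$ and let $\eps>0$. There is $\kappa>0$ such that the following holds for large $i$. For every $t\ge1$ and every smooth $\ell$-form $\omega$ on $S$, there is a smooth $(\ell-1)$-form $\sigma$, supported within $g_t$-distance $1$ of $\supp\omega$, with
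\[
\max_{t'\in\{t+T,\,t+T+s\}}H_{t'}^{\omega+d\sigma}(S)\le\Big(1+\kappa\big(\bar P_\ell/b+3\eps\big)\Big)\max_{t'\in\{t,\,t+s\}}H_{t'}^\omega(S).
\]
\end{proposition}

We first fix the local corrections. By separability and monotone convergence, we can restrict the infimum \eqref{eq:P} to finitely many forms while raising its average by at most $b\eps$. Let $\mathcal S$ be the orbit of this finite set under $O(m-1)\times\{\pm1\}$, and let $P^\eps$ be the minimum over $\mathcal S$. This is a continuous invariant function with average at most $\bar P_\ell+b\eps$. Choose $L\ge\max(4L_0,10)$ so that all forms in $\mathcal S$ are supported in $B(0,L/2)$. Constants $C_\eps$ may depend on these choices, but not on $\kappa$.

The proof has four steps:
\begin{itemize}
\item \textit{Step 1:} Cut the sphere into pieces on which $\omega$ is almost constant.
\item \textit{Step 2:} Select the isolated crossings, and show that the others are rare.
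\item \textit{Step 3:} Correct $\omega$ at each selected crossing.
\item \textit{Step 4:} Sum the contributions.
\end{itemize}
Throughout, $\tau=t+s$ and $t'\in\{t+T,t+T+s\}$.

\medskip
\noindent\textbf{Step 1: The pieces.} Take a maximal $\frac12$-separated set $z_1,z_2,\dots$ for $g_\tau$, and put
\[
Y_a=B_\tau(z_a,\tfrac12)\setminus\bigcup_{a'<a}B_\tau(z_{a'},\tfrac12).
\]
Call $Y_a$ clear if $z_a$ is $s$-clear at time $\tau$. Let $\Lambda_a=Ce^{-\ell s}h_t(z_a)$, with $C$ chosen so that $|\omega|_\tau+|\nabla\omega|_\tau\le\Lambda_a$ on $B_\tau(z_a,5)$. Let $N_a=e^{-\lambda\tau}\Lambda_a^q$.

A unit ball of $g_t$ contains at most $Ce^{ms}$ of the points $z_a$. By Lemma \ref{lem:clear}, only $o(e^{ms})$ of them are not clear. Also $h_t(z)^q\le C\int_{B_t(z,2)}h_t^q\,d\mu_t$ for all $z$, by the definition of $h_t$. It follows that
\begin{equation}\label{eq:weights}
\sum_aN_a\le CH_t(S),\qquad\sum_{a\text{ not clear}}N_a\le o(1)H_t(S).
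\end{equation}
We make no correction on the non-clear pieces. By Lemma \ref{lem:free} at time $\tau$, their total $H^\omega_{t'}$-measure is $o(1)H_t(S)$.

Now fix a clear piece $Y=Y_a$ with $\Lambda_a>0$, and work in its chart $F$. To simplify notation, we divide $\omega$ by $\Lambda_a$ and all the measures $E$ and $H$ by $e^{-\lambda\tau}$, so that $N_a=1$. By Lemma \ref{lem:distortion}(b), $\omega=\alpha+o(1)$ on $Y$, where $\alpha$ is the constant form given by $\omega(z_a)$. In particular,
\begin{equation}\label{eq:Etau}
E_\tau=\big(|\alpha|^q+o(1)\big)\,dw\quad\text{on }Y .
\end{equation}

\noindent\textbf{Step 2: Isolated crossings.} By \eqref{eq:first}, a first crossing of a ray from $Y$ during $[\tau,t']$ can only involve a subspace $W\in\mathcal W$ such that $\rho_W\ge e^{-T}/L_0$ and $B(x_W,L\rho_W)$ meets $F(Y)$. Call such $W$ \emph{relevant}. We \emph{select} $W$ if
\begin{enumerate}
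\item[(i)] $\rho_W\ge e^{-(T-3s)}$;
\item[(ii)] $B(x_W,L\rho_W)\subset F(Y)$;
\item[(iii)] this ball is disjoint from $B(x_{W'},L\rho_{W'})$ for every other $W'\in\mathcal W$ with $\rho_{W'}\ge\rho_W$.
\end{enumerate}
The discs $D_W=D_W(L)$ of selected subspaces are disjoint. We claim that
\begin{equation}\label{eq:rare}
\sum_{W\text{ relevant, not selected}}\rho_W^m\le C_\eps\kappa^2+o(1).
\end{equation}

Failure of (i) contributes $o(1)$ by Lemma \ref{lem:rate}, since $\eta s\to0$. The boundary of $F(Y)$ lies within $o(1)$ of boundedly many Euclidean spheres of radius $\frac12$, and $L\rho_W=o(1)$. So failure of (ii) also contributes $o(1)$. (To obtain uniformity in $Y$, pass to a subsequence along which these spheres converge.)

For (iii), fix the larger subspace $W'$. If $W$ overlaps it, then $|x_W-x_{W'}|\le2L\rho_{W'}$, and the separation of tops gives $\rho_W\le C_\eps e^{-2R}\rho_{W'}$. Apply Lemma \ref{lem:rate} in coordinates where $W'$ has center $0$ and radius $1$. It bounds the sum of these $\rho_W^m$ by $C_\eps\kappa\rho_{W'}^m$. The sum of the $\rho_{W'}^m$ is at most $C\kappa$, which proves \eqref{eq:rare}.

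\medskip
\noindent\textbf{Step 3: The correction.} Let $W$ be selected. Write $\rho=\rho_W$ and $t^-=t_W-\log(10L)$. On $D_W$ we use the coordinate $w=O_W^{-1}(F-x_W)/\rho\in B(0,L)$, where $O_W$ is an orthogonal map taking the last axis to $\nn_W$. In this coordinate, $\omega=\rho^\ell(\alpha_W+o(1))$ with $\alpha_W=O_W^*\alpha$. Choose $\sigma_0\in\mathcal S$ realizing $P^\eps(\alpha_W/|\alpha|)$, and put $\sigma_W=\rho^\ell|\alpha|\sigma_0$. If $\alpha=0$, put $\sigma_W=0$. The form $\sigma$ is the sum of the $\sigma_W$ over all selected $W$ in all clear pieces. It has the required support.

By (iii) and \eqref{eq:first}, the rays from $D_W$ have no crossing during $[\tau,t^-]$. After rescaling, their positions and velocities at time $t^-$ converge smoothly, as functions of $w$, to those of the vertical family. The $R$-neighborhood of the nearby component of the branch locus is isometric to the corresponding neighborhood in $X_0$. Hence, for each fixed $u\ge-\log(10L)$, the metric $g_{t_W+u}$ converges to $\hat g_u$ on $B(0,L)$, uniformly over all selected discs.

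This has two consequences. First, $\supp\sigma_W$ is at $g_{t'}$-distance more than $1$ from the complement of $D_W$, because this already holds at time $t_W\le t'$. So $H_{t'}^{\omega+d\sigma}$ equals $H_{t'}^{\omega+d\sigma_W}$ on $D_W$, and equals $H_{t'}^\omega$ outside all selected discs.

Second, we can choose $s'=s'_i\to\infty$, with $s'\le s$, so slowly that $g_{t^-+s'}$ is $(1+o(1))$-bi-Lipschitz to $\hat g_u$ for $u=s'-\log(10L)$. We have $e^{-2u}\hat g_u\to\hat g$, $q\to m/\ell$ and $\lambda+\ell q=m$. Dominated convergence therefore gives
\[
E_{t^-+s'}^{\omega+d\sigma_W}(D_W)=\rho^m\Big(|\alpha|^q\big(\vol B(0,L)+P^\eps(\alpha_W/|\alpha|)\big)+o(1)\Big).
\]
At time $t^-$, the disc $D_W$ lies in a unit ball. Apply Lemma \ref{lem:free} to this ball and the form $\omega+d\sigma_W$, with waiting time $s'$. Lemma \ref{lem:distortion}(a) and the compactness of $\mathcal S$ give $N\le C_\eps\rho^m$, and (i) ensures that $t^-+s'\le t'$. Using \eqref{eq:Etau}, we obtain
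\begin{equation}\label{eq:disc}
H_{t'}^{\omega+d\sigma}(D_W)\le E_\tau(D_W)+\rho_W^m\Big(|\alpha|^qP^\eps(\alpha_W/|\alpha|)+C_\eps\kappa+o(1)\Big).
\end{equation}

\noindent\textbf{Step 4: The sum.} Consider a point of $Y$ outside the selected discs. If its ray has no crossing during $[\tau,t']$, then $H_{t'}\le E_\tau+o(1)H_t$ at this point, by Lemma \ref{lem:distortion}(b). Otherwise its first crossing involves a relevant, unselected $W$, and the point lies in $D_W(L_0)$. This set lies in a unit ball at time $t_W-\log(10L_0)$, whose $H^\omega_{t'}$-measure is at most $C\rho_W^m$ by Lemmas \ref{lem:distortion}(a) and \ref{lem:free}. These terms are controlled by \eqref{eq:rare}.

Next we sum \eqref{eq:disc}. The quantity $P^\eps(\alpha_W/|\alpha|)$ is a continuous function of $\nn_W$. Since $O(m)$ acts transitively on unit forms of degree $1$ and of degree $m-1$, the mean of this function is the average of $P^\eps$. Lemma \ref{lem:rate} and \eqref{eq:rare} give
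\[
\sum_{W\text{ selected}}\rho_W^m\,P^\eps(\alpha_W/|\alpha|)\le\kappa\big(\bar P_\ell/b+\eps\big)\vol F(Y)+C_\eps\kappa^2+o(1).
\]
Undoing the normalization, and using \eqref{eq:Etau} once more, we find
\[
H_{t'}^{\omega+d\sigma}(Y_a)\le\Big(1+\kappa\big(\bar P_\ell/b+\eps\big)\Big)E_\tau(Y_a)+\big(C_\eps\kappa^2+o(1)\big)N_a+o(1)H_t(Y_a).
\]
If $\Lambda_a=0$, the left side vanishes. Now sum over $a$ using \eqref{eq:weights}, and recall that $E_\tau\le H_\tau$. Choose $\kappa$ so that the first coefficient is positive and $C_\eps\kappa\le\eps$, and then take $i$ large. This proves Proposition \ref{prop:step}. \qed

\medskip
We iterate the proposition, starting from any form $\omega_0$ and any time $t_0\ge1$. With $t_j=t_0+jT$, we obtain forms $\omega_{j+1}=\omega_j+d\sigma_j$ such that
\begin{equation}\label{eq:iterate}
\int_S\big(h^{\omega_j}_{t_j}\big)^q\,d\mu_{t_j}\le C'\exp\Big(\big(m-\ell q+(\bar P_\ell/b+3\eps)\eta\big)t_j\Big),
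\end{equation}
where $C'$ does not depend on $j$.

\subsection{Upper bound}

Let $a>c(n,k)$ and $p=m+a\eta$. Take $\ell=1$ and $q=p$. For small $\eps$ and large $i$, the right side of \eqref{eq:iterate} tends to $0$.

Let $K_0,K_1\subset S$ be disjoint closed sets, and let $f_0$ be a smooth function equal to $0$ near $K_0$ and to $1$ near $K_1$. Start with $\omega_0=df_0$, so that $\omega_j=df_j$ with $f_{j+1}=f_j+\sigma_j$. At step $j$, the support of the form grows by at most $Ce^{-ct_j}$ in the metric $g_1$. So if $t_0$ is large, every $f_j$ equals $0$ on $K_0$ and $1$ on $K_1$.

Cover $S$ by the balls $B_{t_j}(z)$ centered at a maximal $\frac12$-separated set. They are comparable to visual balls of a common radius. Give each ball the weight $2h_{t_j}^{\omega_j}(z)$, which bounds the oscillation of $f_j$ on it. Every curve from $K_0$ to $K_1$ meets balls of total weight at least $1$. The sum of the $p$-th powers of the weights is at most a constant times the left side of \eqref{eq:iterate}, so it tends to $0$.

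The gaps between the $t_j$ are constant. Also, finitely many pairs $(K_0,K_1)$ account for all curves of diameter at least $\delta$. Theorem \ref{thm:cited}(b) now gives, for large $i$,
\begin{equation}\label{eq:upper}
\Confdim(\partial X)\le m+a\eta .
\end{equation}

\subsection{Lower bound}

By Lemma \ref{lem:positive} we can take $0<a<c(n,k)$. Let $p=m+a\eta$, $\ell=m-1$ and $q=p/(p-1)$. By Lemma \ref{lem:dual},
\[
m-\ell q=\frac{a\eta}{p-1},\qquad\frac{\bar P_{m-1}}b=-\frac{c(n,k)}{m-1}.
\]
So again the right side of \eqref{eq:iterate} tends to $0$, for small $\eps$ and large $i$.

Let $u$ be a smooth function on $X$ with $du\in L^p$, and put $f_t(z)=u(\gamma_z(t))$. The Jacobian $d\mu_t/d\mu_1$ grows exponentially, so by H\"older's inequality $f_t$ converges in $L^1(\mu_1)$, and almost everywhere, to a function $f$. For each $j$ there is $t\in[t_j,t_j+1]$ with $\int|df_t|_t^p\,d\mu_t\le\|du\|_p^p$. Let $\omega_0$ be any smooth $(m-1)$-form. Since $d\omega_j=d\omega_0$,
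\[
\Big|\int_Sf_t\,d\omega_0\Big|=\Big|\int_Sdf_t\wedge\omega_j\Big|\le C\|du\|_p\Big(\int_S|\omega_j|_{t_j}^q\,d\mu_{t_j}\Big)^{1/q}\longrightarrow0 .
\]
Hence $\int f\,d\omega_0=0$ for all $\omega_0$, and $f$ is constant. The logarithmic derivative of the Jacobian is at least $c$, so Hardy's inequality along the rays gives $u-f\in L^p(X)$. Thus $L^pH^1(X)=0$, and $p(X)\ge m+a\eta$ for large $i$.

Together with \eqref{eq:upper} and Theorem \ref{thm:cited}(a), this proves Theorem \ref{thm:main}. \qed

\subsection{Large branching degrees}\label{sec:degree}

We now prove Theorem \ref{thm:degree}. In this part, constants depend only on $n$, and we write $P^{(k)}(e)$ for $P_1(e)$ in degree $k$.

\medskip
\noindent\textbf{Strategy.} The branched sphere is conformally a cylinder of circumference $2\pi k$. Far from the pole, a minimizer has almost constant energy per unit length, so shortening the cylinder saves energy, up to an exponentially small error. We then show that the average saving is not exponentially small.

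\medskip
\noindent\textbf{The problem on the cylinder.} Let $\HH=\HH^{m-1}$. The complement of $\partial W_0$ in $S^m$ is conformal to $\HH\times\R/2\pi\Z$. So $\Omega\cup\{\infty\}$ is conformal to $\mathcal C_k=\HH\times\R/2\pi k\Z$, with $\infty$ corresponding to a point $(x_0,0)$.

Dividing $\theta$ by $k$ gives a homeomorphism from $S^m$ to $\partial X_0=\R^m\cup\{\infty\}$ that is quasiconformal outside $\partial W_0$. Since $\partial W_0$ has codimension two, it is removable both for quasiconformal maps \cite[Theorem 35.1]{vaisala} and for $W^{1,m}$. We may therefore pose the minimization problem on $\mathcal C_k$, with no condition at the boundary of $\HH$.

Let $f_e$ be the function $e\cdot\mathcal D$ multiplied by a fixed radial cutoff, equal to $1$ near $\infty$ and supported in the unit ball of $\mathcal C_k$ around $\infty$. Write a competitor as $u=f_e+v$. Then $P^{(k)}(e)$ is the minimum of
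\begin{equation}\label{eq:R}
\mathcal R_e(v)=\int_{\mathcal C_k}\Big(|df_e+dv|^m-|df_e|^m-m|df_e|^{m-2}\langle df_e,dv\rangle\Big)-m\int v\,\Delta_mf_e+C_e
\end{equation}
over all $v$ for which the first integral is finite. Here $C_e$ is bounded and independent of $k$. The $m$-Laplacian $\Delta_mf_e$ vanishes near $\infty$, is bounded and has integral zero. To check \eqref{eq:R}, integrate by parts when $v$ is constant near $\infty$, and then use the density statement in the proof of Lemma \ref{lem:dual}.

The first integrand is comparable to $|df_e|^{m-2}|dv|^2+|dv|^m$. Comparing with $v=0$ shows that $P^{(k)}(e)\le C$, so $c(n,k)$ is bounded. With the Poincar\'e inequality, it also shows that the first integral is at most $C$ for the minimizer $v_e$. On functions satisfying this bound, $\mathcal R_e(v)-C_e$ is uniformly Lipschitz in $e$. Uniform convexity then gives
\begin{equation}\label{eq:holder}
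\|d(v_e-v_{e'})\|_m^m\le C|e-e'| .
\end{equation}

From now on $u=f_e+v_e$ is the minimizer on $\mathcal C_{k+1}$, and $d_x$ is the differential along $\HH$. Since $\partial_\theta v_e\in L^m$, almost all slices $v_e(\cdot,\theta)$ lie in one coset of $W^{1,m}(\HH)$. Let $\bar u$ be the function of least energy in this coset, and put
\[
\mathsf A(e)=\int_\HH|d\bar u|^m .
\]
We have $\|g\|_m\le C\|dg\|_m$ for $g\in W^{1,m}(\HH)$, because $\HH$ has positive Cheeger constant. So on almost every slice with $1\le\theta\le2\pi(k+1)-1$,
\begin{equation}\label{eq:slice}
\mathsf A(e)\le\|d_xu\|_m^m,\qquad\|u-\bar u\|_m\le C\|d_xu\|_m .
\end{equation}

\begin{lemma}\label{lem:shorten}
For large $k$ and all $e$, we have $P^{(k)}(e)\le P^{(k+1)}(e)-\pi\mathsf A(e)+Ce^{-ck}$.
\end{lemma}

\begin{proof}
For $1\le t\le\pi k$, let $\mathcal J_t=[t,2\pi(k+1)-t]$ and
\[
\mathcal X(t)=\int_{\HH\times\mathcal J_t}|du|^m-\mathsf A(e)|\mathcal J_t|\ \ge0 .
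\]
Replace $u$ by $\bar u$ over $\mathcal J_{t+1}$, and interpolate linearly over $\mathcal J_t\setminus\mathcal J_{t+1}$. By \eqref{eq:slice}, the interpolation costs at most $C$ times the energy of $u$ on these two slabs. Minimality gives
\[
\mathcal X(t)\le C\big(\mathcal X(t)-\mathcal X(t+1)+2\mathsf A(e)\big).
\]
Since $\mathcal X(1)\le C$, iteration yields $\mathcal X(\pi k/2)\le Ce^{-ck}+C\mathsf A(e)$.

Now compress $\mathcal J=\mathcal J_{\pi k/2}$, which has length $\pi(k+2)$, by the factor $1-\delta$ with $\delta=2/(k+2)$. This gives a competitor on $\mathcal C_k$. Its energy over the compressed interval is
\begin{align*}
(1-\delta)\int_{\HH\times\mathcal J}\Big(|d_xu|^2+\frac{|\partial_\theta u|^2}{(1-\delta)^2}\Big)^{m/2}
&\le(1-\delta)\int_{\HH\times\mathcal J}|du|^m+C\delta\int_{\HH\times\mathcal J}\big(|du|^m-|d_xu|^m\big)\\
&\le\int_{\HH\times\mathcal J}|du|^m-2\pi\mathsf A(e)+C\delta\,\mathcal X(\pi k/2),
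\end{align*}
where the last step uses \eqref{eq:slice} and $\delta|\mathcal J|=2\pi$. The rest of \eqref{eq:R} is unchanged, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:saving}
For large $k$, the average of $\mathsf A(e)$ over $e$ is at least $\exp(-Ck^{1/m})$.
\end{lemma}

\begin{proof}
First take $e=dw_1$. The map $w_1\mapsto-w_1$ acts on $\mathcal C_{k+1}$ as a reflection of $\HH$ in a hyperplane through $x_0$, and $f_e$ is odd and nonnegative on one side. Consider a minimizing sequence with $v$ constant near $\infty$. By convexity we may take it to be odd. Replacing $u$ by $|u|$ on the positive side, and by $-|u|$ on the other, does not change the energy. So the minimizer $u$ is odd and nonnegative on the positive side. By uniqueness $\bar u$ is also odd, and $\bar u(x_0)=0$.

Let $\delta>0$ be small. Let $D\subset\HH$ be the ball of radius $\delta$ whose center lies at distance $3\delta$ from $x_0$, on the positive perpendicular to the mirror. On $D\times(-\delta,\delta)$ we have $f_e\ge c/\delta$. The mean of $|v_e|$ there is at most $C$, by oddness and the Poincar\'e inequality. So we can fix $\delta$, depending only on $n$, such that $u\ge1$ on at least half of this set.

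Let $\HH^+\supset D$ be the half-space bounded by the hyperplane orthogonal to that perpendicular at distance $\delta$ from $x_0$. Choose $\zeta\colon\HH\to[0,1]$, smooth on the closed ball model, equal to $1$ on $\HH^+$ and supported in the positive side away from the mirror. Then $\int_\HH|d\zeta|^m<\infty$. For $\eps>0$, the function $\zeta^m(u+\eps)^{1-m}$ has finite energy and vanishes near $\infty$. Testing the Euler--Lagrange equation with it, and applying Young's inequality, gives
\[
\int_{\mathcal C_{k+1}}\zeta^m|d\log(u+\eps)|^m\le C\int_{\mathcal C_{k+1}}|d\zeta|^m\le Ck .
\]
Take $\eps=e^{-k}$. There is a slice $\theta\in(-\delta,\delta)$ on which $\log(u+\eps)$ has energy at most $Ck$ over $\HH^+$, and which contains a point $x\in D$ with $u(x,\theta)\ge1$. Almost all slices are continuous, as $m>\dim\HH$.

For a function $g$ on $\HH^+$, H\"older's inequality in polar coordinates at $x$ gives
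\begin{equation}\label{eq:rays}
\int_\Xi\int_0^\infty|dg|\,dr\,d\xi\le C\|dg\|_m ,
\end{equation}
where $\Xi$ is the set of directions of rays from $x$ that stay in $\HH^+$. This uses the integrability of $(\sinh r)^{-(m-2)/(m-1)}$. The measure of $\Xi$ is at least $c$.

Apply \eqref{eq:rays} to $\log(u+\eps)$ on our slice. Along at least half of these rays, $u$ has a limit that is at least $\exp(-Ck^{1/m})$. The function $\bar u$ has the same limits along almost every ray, because $v_e(\cdot,\theta)-\bar u\in W^{1,m}(\HH)$. Morrey's inequality gives $|\bar u(x)|\le C\mathsf A(e)^{1/m}$. Applying \eqref{eq:rays} to $\bar u$, we conclude that $\mathsf A(e)\ge\exp(-Ck^{1/m})$.

Finally, $\mathsf A^{1/m}$ is a quotient seminorm of the slices. Averaging over $\theta\in[1,2]$ and using \eqref{eq:holder},
\[
\big|\mathsf A(e)^{1/m}-\mathsf A(e')^{1/m}\big|\le\|d(v_e-v_{e'})\|_m\le C|e-e'|^{1/m}.
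\]
So, with a larger $C$, the lower bound persists on a cap of radius $\exp(-Ck^{1/m})$ around $dw_1$. This proves the lemma.
\end{proof}

Averaging Lemma \ref{lem:shorten} over $e$ and applying Lemma \ref{lem:saving}, we get
\[
b\big(c(n,k+1)-c(n,k)\big)\ge\pi\exp(-Ck^{1/m})-Ce^{-ck},
\]
which is positive for large $k$. This proves Theorem \ref{thm:degree}. \qed

\end{document}
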